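\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{exas}[thm]{Examples}
\newtheorem{prob}[thm]{Problem}
\newtheorem{sit}[thm]{}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\p}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lin}{\operatorname{Lin}}
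\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ce}[1]{\left\lceil #1\right\rceil}

\title[Affine cones and birational models of hypersurfaces]
{Rational curves on affine cones and birational models of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper is concerned with the question:

\smallskip
\noindent{\it Which fibrations with uniruled fibres can be birational to a
smooth hypersurface of given degree and arbitrary dimension?}
\smallskip

Consider a smooth hypersurface of degree $d\ge3$ and dimension at least $3$,
which is odd-dimensional or very general. We show that on every smooth
projective birational model, the number of rational curves through a general
point in a minimal class of anticanonical degree two is divisible by
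$(d-1)!$, or by $(d-1)!/2$ if the class is even. Both divisors are optimal.
In particular, if the fibres of a birational fibration are smooth
hypersurfaces covered by lines, then their degree is at least $d-1$. The proof
uses jets of curves on the affine cone.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section*{Introduction}
We work over $\C$. Kishimoto, Prokhorov and Zaidenberg \cite{KPZ} related the
automorphisms of the affine cone $X$ over a smooth projective variety $Y$ to
the rulings of $Y$. A $\C_+$-action on $X$ produces a cylinder in $Y$, and if
$Y$ is not birationally ruled then $\Aut(X)$ is the group $\Lin(X)$ of linear
automorphisms \cite[Corollary 2.4]{KPZ}. A ruling is a family of rational
curves with one member through a general point. This leads to a wider
question: how many members through a general point can a complete family of
rational curves on a birational model of $Y$ have? We find a constraint for
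hypersurfaces which does not weaken as the dimension grows.

We say that a smooth hypersurface $Y$ {\em has no primitive cycles} if the
class in $H^*(Y,\Q)$ of every subvariety is a multiple of a power of the
hyperplane class. This holds for all $Y$ of odd dimension, and for very
general $Y$ of even dimension $\ge4$ and degree $\ge3$ \cite{De}.

Let $W$ be a smooth projective variety. We call a numerical class $\beta$ of
curves on $W$ {\em minimal} if, for some ample divisor $A$, every rational
curve through a very general point has $A$-degree at least $A\cdot\beta$. We
call $\beta$ {\em even} if all divisors have even degree on it. If
$-K_W\cdot\beta=2$, then finitely many rational curves of class $\beta$ pass
through a general point. Let $N(\beta)$ be their number.

\begin{thm}\label{main1}
Let $Y\subseteq\PP^{n+1}$ be a smooth hypersurface of degree $d\ge3$ and
dimension $n\ge3$ with no primitive cycles. Let $W$ be a smooth projective
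variety birational to $Y$, and let $\beta$ be a minimal class on $W$ with
$-K_W\cdot\beta=2$. Then $(d-1)!$ divides $2N(\beta)$. If $\beta$ is not
even, then $(d-1)!$ divides $N(\beta)$.
\end{thm}

Larger families of curves are reduced to this case by a blowup. For lines we
obtain the following.

\begin{thm}\label{main2}
Let $Y$ be as above. Suppose that $Y$ is birational to a fibration, possibly
over a point, whose generic fibre is a smooth variety $S\subseteq\PP^r_K$,
geometrically irreducible and covered by lines. Then $(d-1)!$ divides the
degree of the top-dimensional part of the variety of lines through a general
point of $S$. In particular, if $S$ is a complete intersection of type
$(d_1,\ldots,d_s)$ and of Fano index $\ge2$, then
$$(d-1)!\quad\text{divides}\quad d_1!\cdots d_s!\,.$$
\end{thm}

\begin{cor}\label{main3}
Let $Y$ be as above, and let $X$ be the affine cone over $Y$.
\begin{enumerate}
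\item[(a)] If $Y$ is birational to a fibration whose generic fibre is a smooth
hypersurface of degree $d'$ and Fano index $\ge2$, then $d'\ge d-1$.
\item[(b)] If $d\ge5$, then $Y$ is not birational to a fibration in uniruled
surfaces.
\item[(c)] If $d\ge4$, then $Y$ is not birational to a conic bundle.
\item[(d)] $Y$ is not birationally ruled. Hence $\Aut(X)=\Lin(X)$, and $X$
has no nontrivial $\C_+$-action.
\end{enumerate}
\end{cor}

All these bounds are sharp, see Examples \ref{sharp}. The assumption on cycles
cannot be dropped, since there are smooth rational cubic fourfolds.

Section 1 recalls earlier results and fixes the setting. In Section 2 we
express $N(\beta)$ through the character of a variety of jets on $X$, and we
bound the poles of such characters at roots of unity. In Section 3 we show
that they are sums of explicit $q$-hypergeometric terms. Theorem \ref{main1}
is deduced in Section 4 by a $p$-adic estimate. Section 5 contains the
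applications and examples.

\section{Birational models of smooth hypersurfaces}

\subsection{Known results}
Smooth cubic threefolds are irrational \cite{CG}. Smooth hypersurfaces of
degree $n+1$ and dimension $n\ge3$ are birationally superrigid; see
\cite{IM,dF} and the references there. The rationally connected fibrations on
general hypersurfaces of degree $n\gg0$ were described by Pukhlikov \cite{Pu}.
For smaller degrees, Koll\'ar's reduction to positive characteristic
\cite{Ko1}, as refined by Fiammengo \cite{Fi}, gives the following.

\begin{thm}[Koll\'ar, Fiammengo]
A very general hypersurface of dimension $n\ge3$ and degree $d$ is not ruled
if $d\ge2\lceil(n+2)/3\rceil$. It is not birational to a conic bundle if
$d\ge3\lceil(n+2)/4\rceil$.
\end{thm}

A very general cubic fourfold is irrational \cite{KKPY}, and even non-ruled by
a result of N.~Zhang quoted in \cite{Fi}. Very general hypersurfaces of degree
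$\ge4$ are stably irrational in all dimensions \cite{Sch,Ho,BBPZ}. Stable
irrationality, however, does not exclude a ruling. In the other direction,
there are stably rational smooth cubics of every dimension $\ge3$ \cite{TZ},
so Theorem \ref{main1} has no stable analogue.

Several of our tools come from elsewhere. The codimension of a contact locus is
computed as in \cite{ELM}. The hypergeometric terms are modelled on Givental's
mirror formulas in quantum $K$-theory \cite{Gi}, though we use no result of
that theory. Factorization is due to Beilinson and Drinfeld \cite{BD}.
Proposition \ref{compare} is a topological version, with supports, of
Okounkov's factorization lemma \cite[Lemma 5.3.4]{Ok}; see also \cite{Re}.

\subsection{The setting}

\begin{conv}\label{conv}
Until the end of Section 4, $Y$, $W$ and $\beta$ are as in Theorem
\ref{main1}, and $A$ is an ample divisor for which $\beta$ is minimal. We write
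$V=\C^{n+2}$, $X=\{f=0\}\subseteq V$ and $\iota=n+2-d$. We may assume that
$N(\beta)>0$, so that $\iota\ge1$.

Choose a smooth projective $\tilde W$ with birational morphisms to $W$ and
$Y$, such that the exceptional locus over $Y$ is a simple normal crossing
divisor $\sum E_\alpha$. The $E_\alpha$ and the hyperplane class $H$ form a
basis of $\Pic(\tilde W)$, and
$$K_{\tilde W}=-\iota H+\sum a_\alpha E_\alpha,\qquad a_\alpha\ge1 .$$
We record a class of curves on $\tilde W$ as $(e,k)$, where $e$ is its
$H$-degree and $k_\alpha$ its $E_\alpha$-degree. We put $|k|=\sum k_\alpha$ and
$$\delta(e,k)=\iota e-a\cdot k .$$

The curves of class $\beta$ through a general point of $W$ are free, and the
pullback of $T_W$ to each of them is $\cO(2)\oplus\cO^{n-1}$. They avoid any
given subset of codimension two and are transversal to any given reduced
divisor \cite[II.3]{Ko2}. Hence their lifts to $\tilde W$ have one and the same
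class $(e_\beta,k_\beta)$, with $\delta=2$. We denote it again by $\beta$. It
is even exactly when $e_\beta$ and $k_\beta$ are even. {\em All classes $(e,k)$
below satisfy $0\le e\le e_\beta$ and $0\le k\le k_\beta$.}
\end{conv}

\begin{sit}\label{kzero}
Suppose that $k_\beta=0$. Then $N(\beta)$ counts the lines through a general
point of $Y$ if $\iota=2$, and the conics if $\iota=1$. In the first case
$N(\beta)=d!$. In the second $\beta$ is even, and the formula of Coates and
Givental (see \cite{BH}) reads
\begin{equation}\label{conics}
N(\beta)=\frac{(2d)!}{2^{d+1}}-\frac{d!^2}{2}
=\frac{d!}{2}\big((2d-1)!!-d!\big).
\end{equation}
It holds for every smooth $Y$, since all conics through a general point are
irreducible and free. Thus Theorem \ref{main1} is true for $k_\beta=0$, and we
assume from now on that $k_\beta\ne0$.
\end{sit}

\section{Jets on affine cones}

\subsection{Contact loci}

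\begin{sit}\label{jets}
Fix a finite set $\cD$ of base point free divisors on $\tilde W$ which
consists of
\begin{itemize}
\item pullbacks of very ample divisors that span $N^1(W)$ and have $A$ as a
linear combination with positive coefficients;
\item very ample divisors that span $N^1(\tilde W)$.
\end{itemize}
Each has the form $\mu H-\sum b_\alpha E_\alpha$ with $b_\alpha\ge0$. Fix an
integer $L$ greater than $de_\beta$, all the $a_\alpha$ and all these
$b_\alpha$, and so large that Lemma \ref{negative} below applies.

Put $M=L|k|$. Let $J_k$ be the affine space of tuples $((u_\alpha),\gamma)$,
where $u_\alpha\in\C[\tau]$ is monic of degree $k_\alpha$ and
$$\gamma\in V\otimes\C[\tau]/(u^L),\qquad u=\prod u_\alpha .$$
We represent $\gamma$ by a polynomial of degree $<M$. The torus $(\C^*)^2$
acts on $J_k$ by scaling $\gamma$ and $\tau$. We name its characters so that
the coefficient of $\tau^j$ in a coordinate of $\gamma$ has weight
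$\theta q^{-j}$, and the coefficient of $\tau^{k_\alpha-j}$ in $u_\alpha$ has
weight $q^j$.

Let $C_k^\circ\subseteq J_k$ be the set where $u$ has simple roots and the
following holds. At each root of $u_\alpha$, the jet $\gamma$ comes from an arc
in $X\setminus\{0\}$ whose lift to $\tilde W$ meets $E_\alpha$ transversally
and misses the other exceptional divisors. The {\em contact locus} $C_k$ is
the closure of $C_k^\circ$. It is irreducible. It is invariant under the
torus, under translations of $\tau$, and under multiplication of $\gamma$ by
units.

The residue of the volume form of $V$ is a nowhere vanishing $(n+1)$-form
$\Omega$ on $X\setminus\{0\}$, homogeneous of degree $\iota$. Its pullback to
$\tilde W\times_Y(X\setminus\{0\})$ vanishes to order $a_\alpha$ over
$E_\alpha$. Thus the map from transversal jets on this fibre product to jets
on $X$ has a differential with kernel of dimension $a_\alpha$. Therefore
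\begin{equation}\label{dim}
\dim C_k=(n+1)M-a\cdot k,\qquad
\operatorname{codim}_{J_k}C_k=a\cdot k+|k|+M .
\end{equation}
\end{sit}

\begin{sit}\label{fact}
A {\em splitting} of $(u_\alpha)$ is a partition of the set of roots of $u$
into nonempty parts. By the Chinese remainder theorem, a splitting identifies
$J_k$ locally, in the complex topology, with a product $\prod J_{k^{(i)}}$. A
family of equivariant sheaves or complexes $\cE_k$ on the $J_k$ is called
{\em factorizable} if it comes with equivariant identifications
$\cE_k\simeq\boxtimes_i\cE_{k^{(i)}}$ over the spaces of splittings, coherently
compatible with permutations and refinements. The sheaves $\cO_{C_k}$ are
factorizable.
\end{sit}

We write $\tau^ex$ for the point of $J_k$ with $u_\alpha=\tau^{k_\alpha}$ and
$\gamma=\tau^ex$.

\begin{lem}\label{negative}
If $\delta(e,k)<0$ and $L\gg0$, then $\tau^ex\notin C_k$ for general $x\in X$.
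\end{lem}

\begin{proof}
Suppose this fails for infinitely many $L$. Let $K$ be an algebraic closure of
$\C(X)$ and $x\in X(K)$ the generic point. Let $\p_0,\ldots,\p_n$ be the
derivations of $K$ dual to the coordinates $x_0,\ldots,x_n$. For each such $L$
choose a $K[[t]]$-point of $C_k$ with closed point $\tau^ex$ and generic point
in $C_k^\circ$. Take a nonprincipal ultraproduct over $L$. We get a valuation
ring $O$, monic polynomials $u_\alpha\in O[\tau]$, and
$$\gamma\in V\otimes\varprojlim_lO[\tau]/(u^l),\qquad f(\gamma)=0 .$$
The $\p_i$ act on $K[[t]]$ coefficientwise. So they act on $O$, and
$\p_iz\in zO$ for all $z\in O$. Put $g_1=(\p f/\p x_{n+1})(\gamma)$ and
$g_2=\det(\p_i\gamma_j)_{0\le i,j\le n}$. Then
$g_2/g_1=\pm\Omega(\p_0\gamma,\ldots,\p_n\gamma)$.

For a prime $\fp\subset O$, let $\rho_\fp(g)$ be the sum of the orders of $g$
at the distinct roots of $u$ over the residue field of $\fp$. Put
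$j(\fp)=\rho_\fp(g_2)-\rho_\fp(g_1)$. The contact conditions give
$j(0)\ge a\cdot k$. At the maximal ideal $j=(n+1)e-(d-1)e=\iota e$. It
suffices to show that $j$ is nondecreasing.

For $l\gg0$ the number $\rho_\fp(g_i)$ is the dimension of the fibre of the
finitely presented $O$-module $O[\tau]/(u^l,g_i)$. Its Fitting ideals are
principal. Hence $\rho_\fp(g_i)$ changes only finitely often, each time between
two consecutive primes $\fp\subset\fq$. The valuation ring $O_\fq/\fp O_\fq$
has rank one. Over its completed fraction field, $\gamma$ is analytic on the
open unit discs around the roots of $u$. By Weierstrass preparation
$\rho_\fq(g_i)$ counts all zeros of $g_i$ in these discs, while $\rho_\fp(g_i)$
counts those at the roots of $u$.

It remains to see that $g_2/g_1$ has no pole at a zero $z$ of $g_1$. The
derivations extend continuously to the finite extension generated by $z$. Write
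$\gamma=(\tau-z)^b\gamma'$ with $\gamma'(z)\in X\setminus\{0\}$. Then
$$\p_i\gamma=(\tau-z)^b\Big(\p_i\gamma'-\frac{b\,\p_iz}{\tau-z}\,\gamma'\Big).$$
So $g_2/g_1$ is regular at $z$ if $b=0$, and has order at least
$\iota b-1\ge0$ if $b>0$.
\end{proof}

\subsection{Characters at roots of unity}
For $r\ge0$ we put
$$\qf z_r=\prod_{j=1}^r(1-zq^j),\qquad [z]_r=\prod_{j=0}^{r-1}(1-zq^{-j}),
\qquad \qf z_{-r}=1/[z]_r .$$
Thus $[zq^e]_r=\qf z_e/\qf z_{e-r}$. For a tuple $k$ we write
$\qf1_k=\prod\qf1_{k_\alpha}$.

An equivariant complex $\cE$ on $J_k$ has a class
$K_\cE\in\Z[\theta^{\pm1},q^{\pm1}]$, the numerator of its Hilbert series. We
set
\begin{equation}\label{F}
F_{e,k}(\cE)=K_\cE(Pq^e,q)\,
\frac{\qf{P^d}_{de-M}}{\qf1_k\,\qf P_e^{\,n+2}},\qquad \xi=1-P .
\end{equation}
Suppose that $\cE$ is supported on $\{f(\gamma)\equiv0 \bmod u^L\}$. Then
$F_{e,k}(\cE)$ has no pole along $\xi=0$. Indeed, for $k\neq0$ the fraction in
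(\ref{F}) has a simple pole there, while $K_\cE(q^e,q)=0$ because the fixed
locus $\tau^eV$ of the subtorus $\theta=q^e$ is not contained in the support.

\begin{defi}
A function $F\in\Q(q)[[\xi]]$ is {\em $\delta$-tame} if, in the expansion
$(1-q)F=\sum f_j(q)\xi^j$,
$$\ord_\zeta f_j\ge\fl{\frac{1-\delta}{m}}-j$$
for all $j\le n$, all $m\ge1$ and all primitive $m$-th roots of unity $\zeta$.
\end{defi}

For the functions that occur below, it suffices to check that $(1-q)F$ has
multiplicity at least $\lfloor(1-\delta)/m\rfloor$ at the point
$(P,q)=(1,\zeta)$. This is because, after cancelling $\xi$, their denominators
are products of factors $1-P^iq^j$ with $j\ne0$ and of units. Each of $\qf1_r$,
$\qf P_r$, $\qf{P^d}_r$ has multiplicity $\lfloor r/m\rfloor$ at that point.

\begin{lem}\label{jacobian}
Let $k\ne0$, and let $Z$ be a variety of polynomials $\gamma\in V[\tau]$ of
bounded degree such that $((\tau^{k_\alpha}),\gamma\bmod\tau^M)\in C_k$. Then
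the determinant of any $n+2$ tangent vectors at a general point of $Z$, viewed
as elements of $V[\tau]$, is divisible by $\tau^{a\cdot k+M+1}$.
\end{lem}

\begin{proof}
Let $\tilde C$ be the preimage of $C_k$ in the space of tuples
$((u_\alpha),\gamma)$ with $\gamma$ a polynomial of large bounded degree. On
$\tilde C\times\A^1_\tau$ consider the form
$\omega=du\wedge d\gamma_0\wedge\cdots\wedge d\gamma_{n+1}$.

Let $s$ be a local equation of $\{u_\alpha=0\}$ at a general point. There
$f(\gamma)\equiv0\bmod s^L$, and $\gamma$ agrees modulo $s^L$ with a family of
arcs that lift transversally to $E_\alpha$. Extend $\Omega$ locally to $V$, so
that the volume form is $df\wedge\Omega$. The forms $du$, $\gamma^*df$ and
$\gamma^*\Omega$ are forms with logarithmic poles along $s=0$ multiplied by
$s$, $s^L$ and $s^{a_\alpha+1}$, respectively. Hence $\omega$ is divisible by
$s^{a_\alpha+L+1}$. So its remainder modulo the monic polynomial
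$\prod u_\alpha^{a_\alpha+L+1}$ vanishes on the smooth locus of $\tilde C$.

By resolution of singularities and generic smoothness, the remainder also
vanishes on the smooth locus of each subvariety of $\tilde C$. On $Z$ we have
$du=|k|\tau^{|k|-1}d\tau$, and the assertion follows.
\end{proof}

\begin{prop}\label{tame}
$F_{e,k}(\cO_{C_k})$ is $\delta(e,k)$-tame.
\end{prop}

\begin{proof}
Write $F=F_{e,k}(\cO_{C_k})$ and $\delta=\delta(e,k)$. Let $g$ be the element
$(\theta,q)=(\zeta^e,\zeta)$ of the torus. By the localization theorem
\cite[\S\S 5.10, 6.6]{ChG}, the class of $\cO_{C_k}$ vanishes at $g$ to order
at least $c=\operatorname{codim}(C_k^g,J_k^g)$. So the multiplicity of $F$ at
$(1,\zeta)$ is at least
\begin{equation}\label{mult}
c-\sum\fl{\frac{k_\alpha}m}+\fl{\frac{de-M}m}-(n+2)\fl{\frac em}.
\end{equation}
For $m=1$ this is $-\delta$ by (\ref{dim}), as required.

Let $m\ge2$, and take a component of $C_k^g$ of codimension $c$. At its general
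point $u_\alpha=\tau^{k^0_\alpha}u^1_\alpha(\tau^m)$ with $u^1_\alpha(0)\ne0$
and $\deg u^1_\alpha=k^1_\alpha$. Thus $k=k^0+mk^1$. By factorization, the pair
$C_k^g\subseteq J_k^g$ is locally the product of $C^g_{k^0}\subseteq J^g_{k^0}$
and $C_{k^1}\subseteq J_{k^1}$. Hence
$$c=c_0+\sum\fl{k^0_\alpha/m}+a\cdot k^1+(L+1)|k^1| ,$$
where $c_0$ is the codimension of the corresponding family of jets at $\tau=0$
among the $g$-fixed jets. So (\ref{mult}) equals
\begin{equation}\label{mult2}
c_0+a\cdot k^1+\fl{\frac{de-L|k^0|}m}-(n+2)\fl{\frac em}.
\end{equation}
If $k^0=0$, this is at least
$-\lfloor\delta/m\rfloor\ge\lfloor(1-\delta)/m\rfloor$.

Let $k^0\ne0$, and put $r=e-m\lfloor e/m\rfloor$. The fixed jets are the
truncations of the elements of $\tau^rV[[\tau^m]]$. A subspace of codimension
$c_0$ in this free $\C[[\tau^m]]$-module generates a submodule of colength
$\le c_0$. So it contains $n+2$ vectors whose determinant has order at most
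$(n+2)r+mc_0$. Applying this to a general tangent space of our family, with
arbitrary higher order terms added, we get from Lemma \ref{jacobian}
$$(n+2)r+mc_0\ge a\cdot k^0+L|k^0|+1 .$$
Substitution into (\ref{mult2}) gives the lower bound
$\lfloor(1-\delta)/m\rfloor$.
\end{proof}

\subsection{Curves through a general point}
We put $\Pi_{e,k}(q)=F_{e,k}(\cO_{C_k})|_{P=1}$. In this subsection $k\neq0$.

\begin{sit}\label{koszul}
Let $J_k^{\le e}\subseteq J_k$ be the subspace where $\deg\gamma\le e$. For
$x\in X$, let $\Phi_{e,k}(x)$ be the part of $C_k\cap J_k^{\le e}$ where the
coefficient of $\tau^e$ is $x$. On $C_k\cap J_k^{\le e}$ we have $f(\gamma)=0$
identically, since $de<M$. If $\Phi_{e,k}(x)$ is nonempty, then the subtorus
$\theta=q^e$ contracts it to the point $\tau^ex$.

Consider the coefficients of $\tau^j$, $de<j<M$, in $f(\gamma)\bmod u^L$. They
vanish on $C_k$ and on $J_k^{\le e}$. Where $\p f/\p x_{n+1}(x)\ne0$, their
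differentials along $J_k^{\le e}$ are triangular with respect to the
coefficients of $\tau^j$, $e<j<M-(d-1)e$, in $\gamma_{n+1}$. So they can replace
these coefficients among the equations of $J_k^{\le e}$. Let $\mathbf y$ be the
sequence of the remaining coordinate equations. By (\ref{dim}) its length is
\begin{equation}\label{length}
\dim C_k-\delta(e,k)-(n+1).
\end{equation}
The alternating Hilbert series of
$\operatorname{Tor}^{J_k}_*(\cO_{C_k},\cO_{J_k^{\le e}})$ is
$$F_{e,k}(\cO_{C_k})\cdot\frac{1-P^d}{(1-P)^{n+2}}\cdot
\prod_{j=1}^{M-de-1}(1-P^dq^{-j}).$$
The second factor is the Hilbert series of $X$. The third is the contribution
of the equations that vanish on $C_k$. Taking generic ranks over $X$ in each
$q$-degree, we see that {\em $\Pi_{e,k}$ is the alternating character of the
Koszul homology $H_*(\mathbf y;\cO_{C_k})$ over the generic point of $X$.} In
particular, $\Pi_{e,k}\ne0$ implies that $\tau^ex\in C_k$ for all $x\in X$.
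\end{sit}

\begin{sit}
Let $x$ be very general and $((u_\alpha),\gamma)\in\Phi_{e,k}(x)$. Write
$\gamma=B\gamma'$, where $B$ is a monic polynomial and $\gamma'$ has no zeros.
Let $c\colon\PP^1\to\tilde W$ be the lift of $\gamma'$. The sections of a
divisor $D=\mu H-\sum b_\alpha E_\alpha\in\cD$ are given by forms $s$ of degree
$\mu$, and $s(\gamma)$ is divisible by $\prod u_\alpha^{b_\alpha}$ on all of
$C_k$. As $D$ is base point free, for every $t\in\C$ we obtain
\begin{equation}\label{local}
\sum b_\alpha\ord_tu_\alpha\le\mu\ord_tB+\sum b_\alpha\ord_tc^*E_\alpha .
\end{equation}
Summing over $t$ gives
\begin{equation}\label{global}
\deg c^*D\le D\cdot(e,k).
\end{equation}
\end{sit}

\begin{lem}\label{minimal}
Let $x\in X$ be very general. If $\Phi_{e,k}(x)\ne\emptyset$, then
$A\cdot(e,k)\ge A\cdot\beta$. The inequality is strict if $\Phi_{e,k}(x)$
contains a point for which $c$ is constant and $Bu$ has two distinct roots.
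\end{lem}

\begin{proof}
We use induction on $e+|k|$. By (\ref{global}) for a very ample $D$ we have
$e>0$. If $c$ is nonconstant for some point, then the first assertion follows
from (\ref{global}) and the minimality of $\beta$.

Suppose that $\gamma=Bx$ and that $Bu$ has at least two roots. Let $(e_t,k_t)$
be the multiplicities of a root $t$ in $B$ and in the $u_\alpha$. If $k_t\ne0$,
then $\tau^{e_t}x\in C_{k_t}$ by factorization, and so
$A\cdot(e_t,k_t)\ge A\cdot\beta$ by induction. If $k_t=0$, then
$A\cdot(e_t,0)>0$. Summing over $t$ gives $A\cdot(e,k)>A\cdot\beta$.

It remains to show that one of these two kinds of points exists. Let
$C'\subseteq C_k$ be the locus where the roots of $u$ add up to zero. It is a
variety, since $C_k\simeq C'\times\A^1$. If neither kind exists, then
$C'\cap\Phi_{e,k}(x)=\{\tau^ex\}$. The completed local ring of $C'$ at this
point is then finite over the subring generated by the coefficients of
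$\tau^j$, $j\ge e$, in $\gamma$. These have nonpositive weights for the subtorus
$\theta=q^e$. Hence every function of positive weight is nilpotent there, and
so vanishes on $C'$. In particular $\gamma(0)=0$ on $C'$. This is absurd, since
at a point of $C_k^\circ$ we can multiply $\gamma$ by a unit so that some
linear form takes the constant value $1$ on it.
\end{proof}

\begin{prop}\label{count}
The function $(1-q)^2\Pi_\beta$ is a Laurent polynomial, and its value at $q=1$
is $N(\beta)$.
\end{prop}

\begin{proof}
Let $(e,k)=\beta$, and take a point of $\Phi_\beta(x)$ with $c$ nonconstant. By
minimality, (\ref{global}) is an equality for all $D\in\cD$ pulled back from
$W$, and $c$ is birational onto its image. So $c$ parametrizes one of the
$N(\beta)$ curves through the point $[x]$, and $B=1$. Then (\ref{local}) is an
equality for all $D$ and $t$, so $u_\alpha$ is the equation of $c^*E_\alpha$.
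Conversely, each of these curves gives points of $\Phi_\beta(x)\cap C_k^\circ$.
By Lemma \ref{minimal}, $\Phi_\beta(x)$ is therefore the union of $N(\beta)$
surfaces. Each is the image of a finite birational map
$$\A^2\ni(\lambda,t)\longmapsto
\Big(\lambda^{k_\alpha}u_\alpha\big(\tfrac{\tau-t}\lambda\big),\
\lambda^e\gamma\big(\tfrac{\tau-t}\lambda\big)\Big),$$
where $\lambda$ and $t$ have weight $q$. The subtorus acts freely off the point
$\tau^ex$. So by \ref{koszul} the only pole of $\Pi_\beta$ in $\C^*$ is $q=1$,
and its order is at most two.

Consider a first order deformation of a point with $\lambda\neq0$ in the scheme
$\Phi_\beta(x)$. For a very ample $D\in\cD$, the polynomials
$s(\gamma)/\prod u_\alpha^{b_\alpha}$ define a deformation of $c$ that fixes
$c(\infty)$. This deformation determines those of $\gamma$ and of the
$u_\alpha$. Thus the tangent space embeds in
$H^0(c^*T_{\tilde W}(-\infty))\simeq\C^2$. By (\ref{length}), $C_k$ is smooth at
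this point and $\mathbf y$ is part of a regular system of parameters. Hence
each surface contributes $(1-q)^{-2}$ to the leading term of $\Pi_\beta$.
\end{proof}

\section{A hypergeometric expansion}

Put $c=\lfloor n/2\rfloor+1$. Choose a smooth hypersurface $Y_1=\{f_1=0\}$ of
degree $d$ which contains a linear space $\PP(\Lambda)$ of dimension $n-c$.
Join $f_0=f$ to $f_1$ by a piecewise linear path $f_t$, $t\in I=[0,1]$, of
equations of smooth hypersurfaces $Y_t$, constant near the ends. We shall
deform the sheaves $\cO_{C_k}$ along this path into explicit complexes.

\subsection{Standard complexes}

\begin{sit}\label{labels}
A {\em label} $\lambda$ consists of a nonzero tuple $\kappa=(\kappa_\alpha)$,
a character $\chi$ of the torus, a parity, and integers $b$, $0\le j\le n$ and
$t_0,\ldots,t_j\ge0$. We require that $0\le b\le\lceil L|\kappa|/d\rceil$, and
that $j=0$ if $db\ge L|\kappa|$. To a label we attach the numbers
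$$v_0=t_0,\qquad v_i=t_i+1\ \ (1\le i\le j),\qquad v_i=0\ \ (j<i\le n).$$
We put $\epsilon=1$ if $j\ge c$ and $\epsilon=0$ otherwise, and
$\ell=\min(db+\epsilon,L|\kappa|)$. A label is {\em admissible} if either
$b>e_\beta$, or $\chi$ is a power of $q$ and
\begin{equation}\label{adm}
|v|=v_0+\cdots+v_n\ge1-\delta(b,\kappa).
\end{equation}

Fix a finite family of labels, with repetitions allowed. For a tuple
$\nu=(\nu_\lambda)$ with $\sum\nu_\lambda\kappa_\lambda=k$, consider monic
polynomials $w_\lambda$ of degree $\nu_\lambda$. For a function $b$ on the
labels we write $w^b=\prod w_\lambda^{b_\lambda}$ and
$b(\nu)=\sum\nu_\lambda b_\lambda$. Put $u_\alpha=w^{\kappa_\alpha}$. Let
$J_\nu$ be the space of $((w_\lambda),\gamma)$ with
$$\gamma=w^b\gamma'\in V\otimes\C[\tau]/(u^L),\qquad
\gamma'\bmod w^\epsilon\in\Lambda\otimes\C[\tau]/(w^\epsilon).$$
It is finite over $J_k$. On $J_\nu$ we take the tensor product of:
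\begin{itemize}
\item the Koszul complex of the section $f_1(\gamma)$ of the bundle
$(w^\ell)/(u^L)$;
\item for $0\le i\le n$, the Koszul complex of the zero section of the bundle
$(w^{b+\epsilon})/(w^{b+v_i})$ if $1\le i\le c$, and of $(w^b)/(w^{b+v_i})$
otherwise. The torus acts on these bundles as on a coordinate of $\gamma$,
except that for $i=0$ the weights of the fibre coordinates are multiplied by
$q^{-1}$;
\item the character $\prod\chi_\lambda^{\nu_\lambda}$;
\item for each odd label, the determinant line of $\C[\tau]/(w_\lambda)$, of
weight $q^{\nu_\lambda(\nu_\lambda-1)/2}$, placed in degree $\nu_\lambda$.
\end{itemize}
The {\em standard complex} $\cE_k$ is the direct sum over $\nu$ of the direct
images of these products on $J_k$. By the Chinese remainder theorem the family
$(\cE_k)$ is factorizable.
\end{sit}

\begin{sit}
Abbreviate $b(\nu)$, $\epsilon(\nu)$, $\ell(\nu)$, $v_i(\nu)$ to $b$,
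$\epsilon$, $\ell$, $v_i$. Up to a signed character, the class of the summand
$\nu$ is
$$\frac{\qf1_k}{\qf1_\nu}\,[\theta]_b^{n+2}\,
\frac{[\theta^d]_M}{[\theta^d]_\ell}\,[\theta q^{-b}]_\epsilon\,
[\theta q^{-b-1}]_{v_0}\prod_{i=1}^n[\theta q^{-b}]_{v_i}.$$
If $b>e$, its contribution to $F_{e,k}$ is divisible by $\xi^{n+1}$. Suppose
that $g=e-b\ge0$ and that the labels are admissible. Then $\ell=db+\epsilon$,
and the contribution is a signed power of $q$ times
\begin{equation}\label{T}
T_{g,\nu}=\frac{\qf{P^d}_{dg-\epsilon}}
{(1-Pq^g)\,\qf1_\nu\,\qf P_{g-\epsilon}\,\qf P_{g-1-v_0}
\prod_{i=1}^n\qf P_{g-v_i}} .
\end{equation}
\end{sit}

\begin{lem}\label{modeltame}
If the labels are admissible, then $T_{g,\nu}$ is $\delta(e,k)$-tame.
\end{lem}

\begin{proof}
Put $D=dg-\epsilon$ and $\delta=\delta(e,k)$. The indices in the denominator of
(\ref{T}), including the $\nu_\lambda$, add up to $D+\sigma-1$, where by
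(\ref{adm})
$$\sigma=\iota g+\sum\nu_\lambda(1-|v_\lambda|)\le\delta .$$
For $m=1$ the multiplicity of $T_{g,\nu}$ is $-\sigma$. If $m\nmid g$, it is at
least
$$\fl{D/m}-\fl{(D+\delta-1)/m}\ge\fl{(1-\delta)/m}.$$
Finally let $m\ge2$ divide $g$. Then $D\equiv g-\epsilon\bmod m$, so the
multiplicity is at least $-1+(1-\delta)/m$. Equality would force $m$ to divide
$\delta-1$ and all the $\nu_\lambda$. But then $m$ would divide $e$ and $k$,
and hence $\delta$, which is impossible. So the inequality is strict, and the
multiplicity is at least $\lfloor(1-\delta)/m\rfloor$.
\end{proof}

Statements like the next one are familiar from the theory of quantum invariants,
cf.\ \cite{HL}. We write $\phi_m$ for the $m$-th cyclotomic polynomial.

\begin{lem}\label{ideal}
For $t,j\ge0$, the products $\qf1_{t_0}\cdots\qf1_{t_j}$ with $\sum t_i=t$
generate the principal ideal of $\Z[q^{\pm1}]$ with generator
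$\prod_m\phi_m^{\max(0,\lfloor(t+j)/m\rfloor-j)}$.
\end{lem}

\begin{proof}
We may assume that $j\ge1$. Put $s_i=t_i+1$ and $s=\sum s_i$. The exponent of
$\phi_m$ in the product is $\sum\lceil s_i/m\rceil-j-1$, and
\begin{equation}\label{ceil}
\sum\ce{s_i/m}\ge\max(\ce{s/m},\,j+1).
\end{equation}
This gives one inclusion. We check the other at each maximal ideal. The $m$ for
which $\phi_m$ lies in that ideal, together with $1$, form an infinite chain
under divisibility. We need $s_i$ that give equality in (\ref{ceil}) along the
whole chain.

Let $m_1$ be the last member with $\lceil s/m_1\rceil\ge j+1$, and let $m_2$ be
the next. Then $\lceil s/m_1\rceil\le jm_2/m_1$. So $\lceil s/m_1\rceil$ is a
sum of $j+1$ integers from $[1,m_2/m_1]$. Multiply them by $m_1$, and decrease
one of the results by $m_1\lceil s/m_1\rceil-s$. These are the required $s_i$.
\end{proof}

\subsection{Deforming the contact loci}

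\begin{prop}\label{compare}
There is a finite family of admissible labels such that
$K_{\cO_{C_k}}=K_{\cE_k}$ for all $k\le k_\beta$.
\end{prop}

We use topological $K$-theory for the compact torus $\T=(S^1)^2$. A
{\em complex} now means a bounded complex of topological $\T$-vector bundles. We
regard it as an object of the derived $\infty$-category of modules over the
sheaf of continuous functions, so that complexes can be glued along finite
covers. An equivariant coherent complex on $J_k$ defines such an object,
compatibly with external products. All our spaces are semialgebraic. Homotopy
classes of complexes on a space $S$ that are exact off a closed subset $Z$ form
the group $K^0_Z(S)=K^0_\T(S,S\setminus Z)$. These groups belong to a cohomology
theory with Thom isomorphisms \cite{Se,BFM}.

\begin{proof}
Let $\cZ\subseteq J_k\times I$ be given by $f_t(\gamma)\equiv0\bmod u^L$. We
construct complexes $\cH_k$ on $J_k\times I$, exact off $\cZ$, which restrict to
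$\cO_{C_k}$ at $t=0$ and to $\cE_k$ at $t=1$. This will prove the proposition.
The construction is by induction on $|k|$. At each stage we require, for some
$\eta>0$, that the $\cH_k$ factorize over $I$ for all {\em $\eta$-splittings},
compatibly with the factorizations at the two ends. Here an $\eta$-splitting is
one whose parts are at mutual distance $>\eta$.

\smallskip
\noindent{\em Step 1: the obstruction.}
Suppose that the complexes and the labels have been chosen for all smaller
values of $|k|$. Two $\eta$-splittings have a common refinement which is an
$\eta$-splitting. So the external products of the earlier complexes glue to a
complex over the locus where a nontrivial $\eta$-splitting exists. This locus
contains the set $U\subseteq J_k$ where the set of roots has diameter
$\ge|k|\eta$. Together with $\cO_{C_k}$ and $\cE_k$, we obtain a complex on
$$B=(U\times I)\cup(J_k\times\{0,1\}),$$
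exact off $\cZ$. The obstruction to extending its class to $J_k\times I$ lies in
$K^1_\cZ(J_k\times I,B)$.

Let $\Delta\subseteq J_k$ be the locus where $u$ has a single root. Real scaling
of $\tau$ retracts $J_k\setminus\Delta$ onto $U$ and preserves $\cZ$. Hence
$K$-theory relative to $U$ is $K$-theory with supports in
$\cZ\cap(\Delta\times I)$. We stratify this set by the order $b$ of $\gamma$ at
the root. For $db<M$ and fixed $t$, the stratum is an iterated affine bundle
over the punctured cone over $Y_t$. Its $K$-theory is $K^*(Y_t)[q^{\pm1}]$, with
$\theta q^{-b}$ acting as $P=[\cO(-1)]$. The remaining locus
$b\ge\lceil M/d\rceil$ is an affine space, independent of $t$. By Ehresmann's
theorem, the Thom isomorphism and the five lemma, the restriction of
$K^*_\cZ(J_k\times I,U\times I)$ to any value of $t$ is an isomorphism. The
exact sequence of the triple $(J_k\times I,B,U\times I)$ now gives
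$$K^1_\cZ(J_k\times I,B)\simeq R:=K^0_{\cZ_1\cap\Delta}(J_k),$$
where $\cZ_1$ is the fibre at $t=1$.

Thus there is $o\in R$ such that the class on $B$ extends once $o$ is added to
$\cE_k$. In particular,
\begin{equation}\label{ends}
[\cO_{C_k}]\ \text{ and }\ [\cE_k]+o\ \text{ are the two ends of a class in }
K^0_\cZ(J_k\times I).
\end{equation}
A new label with $\kappa=k$ adds to $\cE_k$ one summand supported on $\Delta$,
and subtracts its class from $o$. It changes no other $\cE_{k'}$ with
$|k'|\le|k|$. We shall make $o$ zero by adding admissible labels of this kind.

Once this is done, the complex on $B$ extends up to homotopy. We insert the
homotopy in a collar of $B$, given by scaling $\tau$ and by the coordinate $t$.
The resulting $\cH_k$ has the prescribed ends, and it agrees with the glued
complex where the diameter is at least $(|k|+1)\eta$. Replacing $\eta$ by this
number, after all $k$ of the given size have been treated, completes the
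inductive step.

\smallskip
\noindent{\em Step 2: the leading term.}
Suppose that $o$ comes from a class supported on the strata of order $\ge b$,
where $db<M$. Let $o_b\in K^0(Y_1)[q^{\pm1}]$ be its restriction to the stratum
$b$. Put
$$z_j=\xi^j\quad(0\le j<c),\qquad
z_j=\xi^{j-c}[\cO_{\PP(\Lambda)}]\quad(c\le j\le n).$$
The cohomology of $Y_1$ is torsion free. By the Lefschetz theorem and Poincar\'e
duality, the $z_j$ form a basis of the group of classes in $K^0(Y_1)$ whose
Chern character is a polynomial in the hyperplane class. We claim that
\begin{equation}\label{ob}
o_b=\sum h_j(q)z_j,\qquad h_j\in\Z[q^{\pm1}].
\end{equation}

To see this, restrict (\ref{ends}) to $\tau^b(V\setminus\{0\})$. There the group
with supports is $K^0(Y_t)[q^{\pm1}]$, which does not depend on $t$. The
restriction of $\cO_{C_k}$ is algebraic on $Y$, so its Chern character has no
primitive part by our assumption on $Y$. The restriction of $\cE_k$ is a
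combination of twists of $\cO_{Y_1}$ and $\cO_{\PP(\Lambda)}$, so it has none
either. The restriction of $o$ is $o_b$ times a product of factors $1-P^iq^l$
with $l\ne0$. This multiplies the primitive part by a nonzero Laurent polynomial
in $q$. Hence $o_b$ has no primitive part, and (\ref{ob}) follows.

A label with $\kappa=k$ and integers $b,j,t_0,\ldots,t_j$ gives a class
supported on the strata of order $\ge b$. Its restriction to the stratum $b$ is
\begin{equation}\label{gen}
\pm q^l\,\qf1_{t_0}\cdots\qf1_{t_j}\,z_j+
(\text{terms in }z_{j+1},\ldots,z_n).
\end{equation}
Any sign and any $l$ can be obtained by choosing the parity and a power $\chi$
of $q$.

\smallskip
\noindent{\em Step 3: cancelling it.}
Let $j$ be minimal with $h_j\ne0$. Suppose first that $b\le e_\beta$. The class
$K_o(Pq^b,q)$ modulo $\xi^{n+2}$ is the restriction of $o$ to
$\tau^b(V\setminus\{0\})$ without supports. So $F_{b,k}(o)$ modulo $\xi^{n+1}$
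depends only on $o_b$. By (\ref{T}) with $g=0$,
$$(1-q)F_{b,k}(o)=\mathrm{const}\cdot h_j(q)\,\xi^j+O(\xi^{j+1}),
\qquad\mathrm{const}\in\{1,1/d\}.$$
By (\ref{ends}) we have $F_{b,k}(o)=F_{b,k}(\cO_{C_k})-F_{b,k}(\cE_k)$. By
Proposition \ref{tame} and Lemma \ref{modeltame} this is $\delta$-tame, where
$\delta=\delta(b,k)$. Thus $h_j$ vanishes to order at least
$\lfloor(1-\delta)/m\rfloor-j$ at the primitive $m$-th roots of unity.

Put $t=\max(0,1-\delta-j)$. By Lemma \ref{ideal}, $h_j$ is a finite sum of terms
$\pm q^l\qf1_{t_0}\cdots\qf1_{t_j}$ with $\sum t_i=t$. The corresponding labels
have $|v|=t+j\ge1-\delta$, so they are admissible. By (\ref{gen}), adding them
removes $h_j$. If $b>e_\beta$, then every label is admissible, and we do the
same with $t=0$.

Proceeding through $j=0,\ldots,n$ we make $o_b$ zero. Then $o$ comes from the
strata of order $\ge b+1$, and we repeat. In the end $o$ comes from the affine
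space $b\ge\lceil M/d\rceil$. There it is a sum of signed characters, and it is
removed by labels with $b=\lceil M/d\rceil>e_\beta$ and $j=t_0=0$.
\end{proof}

\section{Divisibility of the number of curves}

\subsection{A $p$-adic estimate}

\begin{lem}\label{padic}
Fix $\delta\ge0$. Consider functions
$$T=\frac{\qf1_D}{(1-q^g)\prod_i\qf1_{r_i}},\qquad
g\ge1,\quad 0\le r_i\le g,\quad D\ge(d-1)g,$$
which have a pole of order at most $\delta$ at $q=1$ and at most simple poles
elsewhere. If a $\Z[q^{\pm1}]$-linear combination $G$ of the functions
$(1-q)^\delta T$ is a Laurent polynomial, then $(d-1)!$ divides $G(1)$.
\end{lem}

\begin{proof}
By Gauss's lemma $G(1)\in\Z$. Fix a prime $p$ and work over $\C_p$. For a
rational function $E$, let $E^+$ be $E$ minus its principal parts at the poles
in the disc $|q-1|<1$. Since $G=G^+$, it suffices to prove that
\begin{equation}\label{val}
v_p\big(E^+(1)\big)>v_p\big((d-1)!\big)-1
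\end{equation}
for $E=h(q)(1-q)^\delta T$ with $h\in\Z[q^{\pm1}]$.

Let $p^s\le g<p^{s+1}$. Put $\rho=|\zeta-1|$, where $\zeta$ is a root of unity
of order $p^{s+1}$. The poles of $E$ in the disc are roots of unity of order
$\le p^s$, so they lie inside the circle $|q-1|=\rho$. Hence $E^+(1)$ is the
constant term of the Laurent expansion of $E$ on this circle. Its valuation is
at least the Gauss valuation of $E$ there.

The Gauss valuation of $\phi_{p^r}$ is $1$ for $r>s$ and $p^{r-s-1}$ for
$1\le r\le s$. That of $\phi_m$ is $0$ if $m$ is not a power of $p$. In
$(1-q)^\delta T$, the exponent of $\phi_1$ is nonnegative, that of $\phi_{p^r}$
is at least $-1$ for $1\le r\le s$, and for $r>s$ it equals
$$\fl{D/p^r}\ge\fl{(d-1)/p^{r-s}} .$$
By Legendre's formula, the valuation of $E$ is at least
$v_p((d-1)!)-\sum_{r=1}^sp^{r-s-1}$. The last sum is less than $1$, which proves
(\ref{val}).
\end{proof}

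\subsection{Proof of Theorem \ref{main1}}
Form the series $\Pi=\sum\Pi_{e,k}Q^{e,k}$, modulo the monomials that do not
divide $Q^\beta$. We grade such series by $\delta(e,k)$ and denote their
components by superscripts. We know three things about $\Pi$.
\begin{enumerate}
\item[(i)] $\Pi^{(\delta)}=0$ for $\delta<0$, by Lemma \ref{negative} and
\ref{koszul}.
\item[(ii)] The coefficients of $\Pi^{(0)}$ and of $(1-q)\Pi^{(1)}$ are Laurent
polynomials, by Proposition \ref{tame}. They lie in $\Z[q^{\pm1}]$, since every
$\Pi_{e,k}$ lies in $\Z((q))$. The constant term of $\Pi^{(0)}$ is $1$.
\item[(iii)] $Q^\beta$ is not a product of two or more nonconstant monomials
occurring in $\Pi$. Indeed, one factor would have $k\ne0$, and hence $A$-degree
$\ge A\cdot\beta$ by Lemma \ref{minimal}, while the others have positive
$A$-degree.
\end{enumerate}

Choose labels as in Proposition \ref{compare}. Call a label {\em trivial} if
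$v=0$. By (\ref{adm}), a trivial label with $b\le e_\beta$ has
$\delta(b,\kappa)\ge1$. By (\ref{T}) it contributes to $\Pi$ an overall factor
$$\sum_\nu\frac{y^\nu}{\qf1_\nu}\qquad\text{or}\qquad
\sum_\nu\frac{(-y)^\nu q^{\nu(\nu-1)/2}}{\qf1_\nu},\qquad y=\chi Q^{b,\kappa},$$
according to its parity. By Euler's identity these two series are inverse to
each other. Let $S$ be the inverse of the product of all such factors. Then
$S=1+S^{(1)}+S^{(2)}+\cdots$, and the coefficients of $(1-q)S^{(1)}$ are Laurent
polynomials. The same holds for $(1-q)^2S^{(2)}$, except that in even classes
there may be a simple pole at $q=-1$. Put
$$\Psi=\Pi/\Pi^{(0)},\qquad R=\Psi S .$$
By (i),
$$R^{(1)}=\Psi^{(1)}+S^{(1)},\qquad
R^{(2)}=\Psi^{(2)}+\Psi^{(1)}S^{(1)}+S^{(2)} .$$
By (iii), $\Psi_\beta=\Pi_\beta$. In view of (ii) and Proposition \ref{count},
the following are therefore Laurent polynomials: the coefficients of
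$(1-q)R^{(1)}$; the function $(1+q)(1-q)^2R_\beta$; and, if $\beta$ is not even,
the function $(1-q)^2R_\beta$.

Let $\psi_\delta$, $s_\delta$, $r_\delta$ be the values at $q=1$ of
$(1-q)^\delta$ times $\Psi^{(\delta)}$, $S^{(\delta)}$, $R^{(\delta)}$. The
formulas for the factors of $S$ show that $s_2=s_1^2/2$. So
$r_2=\psi_2+(r_1^2-\psi_1^2)/2$. By (iii), $Q^\beta$ does not occur in
$\psi_1^2$. Proposition \ref{count} now gives
\begin{equation}\label{final}
N(\beta)=(r_2)_\beta-\tfrac12(r_1^2)_\beta .
\end{equation}

On the other hand, each coefficient of $R^{(\delta)}$ is a
$\Z[q^{\pm1}]$-linear combination of $\delta$-tame terms $T_{g,\nu}|_{P=1}$ in
which $\nu$ involves no trivial label. We examine the nonzero terms for
$\delta=1,2$.

A negative index in the denominator of (\ref{T}) produces a zero at $P=1$. The
numerator has a pole there only if $\epsilon(\nu)>dg$. That pole is simple, and
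in this case both $g-\epsilon(\nu)$ and $g-v_1(\nu)$ are negative. So for $g=0$
a nonzero term has $v_i(\nu)=0$ for all $i\ge1$. It is a signed power of $q$
times $\qf1_{v_0(\nu)}/\qf1_\nu$, where $\sum\nu_\lambda\le v_0(\nu)$. This is a
Laurent polynomial, and it does not contribute to $r_\delta$.

For $g\ge1$ all indices of a nonzero term are nonnegative. Then
$\epsilon(\nu)\le g$, and so $dg-\epsilon(\nu)\ge(d-1)g$. Also
$\nu_\lambda\le\max_iv_i(\nu)\le g$, because $\lambda$ is not trivial. By
tameness, the term has a pole of order at most $\delta$ at $q=1$ and at most
simple poles elsewhere. Thus Lemma \ref{padic} applies.

We conclude that $(d-1)!$ divides all coefficients of $r_1$ and the number
$2(r_2)_\beta$. If $\beta$ is not even, it divides $(r_2)_\beta$. Since $(d-1)!$
is even, it also divides the coefficients of $r_1^2/2$. The theorem follows from
(\ref{final}). \qed

\section{Fibrations birational to hypersurfaces}

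In this section $Y$ is as in Theorem \ref{main1}.

\begin{lem}\label{fibre}
Let $Y$ be birational to a fibration with smooth projective geometrically
irreducible generic fibre $S$, and let $A$ be an ample divisor on $S$. Suppose
that the rational curves of least $A$-degree through a general geometric point
of $S$ all have anticanonical degree $2$. Let $N$ be their number. Then $(d-1)!$
divides $2N$. It divides $N$ if some divisor on $S$ has odd degree on all these
curves.
\end{lem}

\begin{proof}
Choose a smooth projective model $W\to B$ with generic fibre $S$, and an ample
divisor on $W$ that restricts to a multiple of $A$. Add to it a large multiple
of the pullback of an ample divisor on $B$. Then our curves are exactly the
rational curves of least degree through a very general point of $W$. Apply
Theorem \ref{main1} to each of their classes and take the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
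The lines through a general point of $S$ are free, so they form a smooth
subvariety of the projectivized tangent space. Let $m$ be its dimension and $N$
the degree of its $m$-dimensional part. The lines in this part have
anticanonical degree $m+2$. If $m=0$, Lemma \ref{fibre} applies to the
hyperplane class $H$ of $S$.

If $m>0$, blow up a general linear section of $S$ of codimension $m+1$, and let
$E$ be the exceptional divisor. Exactly $N$ lines through a general point meet
the centre. Their proper transforms have anticanonical degree $2$ and $H$-degree
$1$. The divisor $H-E$ is base point free and $3H-E$ is ample. So these $N$
curves are the ones of least $(3H-E)$-degree, and Lemma \ref{fibre} applies
again.

For a complete intersection of index $\ge2$, the lines through a general point
are cut out by equations of degrees $1,\ldots,d_i$ for each $i$. Hence
$N=d_1!\cdots d_s!$.
\end{proof}

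\begin{proof}[Proof of Corollary \ref{main3}]
Theorem \ref{main2} gives (a). The case $d'=1$ shows that $Y$ is not ruled. The
rest of (d) follows from \cite[Corollary 2.4]{KPZ}, since $\Aut(Y)$ is finite.
For (c), apply Lemma \ref{fibre} to a conic, for which $N=1$.

A geometrically uniruled surface over a field of characteristic zero is
birational to a conic bundle or to a del Pezzo surface \cite[III.2]{Ko2}. So
for (b) it remains to treat del Pezzo fibres. After blowing up a general point
of degree $3$ on a form of $\PP^2$, we may assume that $K_S^2\le8$. For $A=-K_S$
the numbers $N$ are as follows:
$$\begin{array}{c|cccccccc}
K_S^2&8&7&6&5&4&3&2&1\\ \hline
N&1\text{ or }2&2&3&5&10&27&138&5130
\end{array}$$
Indeed, a class of conics contributes $1$, a class of arithmetic genus one
contributes $12$, and the class $-2K_S$ in degree one contributes $90$
\cite{GP}. Thus $138=126+12$ and $5130=2160+240\cdot12+90$. In no case is $2N$
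divisible by $24$, whereas $(d-1)!$ is for $d\ge5$.
\end{proof}

\begin{exas}\label{sharp}
Let $n\ge2d-1$ be odd.

1. Take a smooth $Y$ of degree $d$ that contains a linear space $\PP^{d-1}$.
The projection from this space is a fibration in hypersurfaces of degree $d-1$
in $\PP^d$, with smooth generic fibre. The lines in the fibres form a minimal
class on the blowup, which is not even, and $N(\beta)=(d-1)!$. So Theorem
\ref{main2}, Corollary \ref{main3}(a) and the second assertion of Theorem
\ref{main1} are sharp.

2. Let $Y$ contain a linear space $\PP^{d-2}$. Now the fibres are hypersurfaces
of degree $d-1$ in $\PP^{d-1}$, and the conics in them form an even minimal
class. By (\ref{conics}), $N(\beta)$ is an odd multiple of $(d-1)!/2$. For
$d=3,4,5$ it equals $1$, $27$, $972$. So the factor $2$ in Theorem \ref{main1}
is needed in every degree. For $d=3$ we get a conic bundle, and for $d=4$ a
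fibration in cubic surfaces. Hence the bounds in Corollary \ref{main3}(b),(c)
are sharp as well.
\end{exas}

We used minimality only to identify the curves that contribute to $\Pi_\beta$,
and the assumption on cycles only to prove (\ref{ob}).

\begin{prob}
Does Theorem \ref{main1} hold for all classes of anticanonical degree two? What
replaces $(d-1)!$ for hypersurfaces with primitive cycles?
\end{prob}

\begin{thebibliography}{KKPY}
\bibitem[BFM]{BFM} P.~Baum, W.~Fulton, R.~MacPherson, {\em Riemann--Roch and
topological $K$-theory for singular varieties}, Acta Math. 143 (1979).
\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, {\em Chiral algebras}, Amer. Math.
Soc., 2004.
\bibitem[BBPZ]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, Z.~Zhang,
{\em Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.
\bibitem[BH]{BH} L.~Bonavero, A.~H\"oring, {\em Counting conics in complete
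intersections}, arXiv:0804.1627.
\bibitem[ChG]{ChG} N.~Chriss, V.~Ginzburg, {\em Representation theory and
complex geometry}, Birkh\"auser, 1997.
\bibitem[CG]{CG} C.~H.~Clemens, P.~Griffiths, {\em The intermediate Jacobian of
the cubic threefold}, Ann. of Math. 95 (1972).
\bibitem[dF]{dF} T.~de Fernex, {\em Birationally rigid hypersurfaces}, Invent.
Math. 192 (2013); erratum, 203 (2016).
\bibitem[De]{De} P.~Deligne, {\em Le th\'eor\`eme de Noether}, SGA 7 II,
Expos\'e XIX, Lecture Notes in Math. 340, Springer, 1973.
\bibitem[ELM]{ELM} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, {\em Contact loci in
arc spaces}, Compos. Math. 140 (2004).
\bibitem[Fi]{Fi} E.~Fiammengo, {\em Hypersurfaces that are far from ruled},
arXiv:2611.22972.
\bibitem[Gi]{Gi} A.~Givental, {\em Permutation-equivariant quantum $K$-theory V,
VIII}, preprints, 2015.
\bibitem[GP]{GP} L.~G\"ottsche, R.~Pandharipande, {\em The quantum cohomology of
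blow-ups of $\PP^2$ and enumerative geometry}, J. Differential Geom. 48 (1998).
\bibitem[HL]{HL} K.~Habiro, T.~T.~Q.~L\^e, {\em Unified quantum invariants for
integral homology spheres associated with simple Lie algebras}, Geom. Topol. 20
(2016).
\bibitem[Ho]{Ho} J.~Hotchkiss, {\em The rationality problem for hypersurfaces of
degree at least five}, arXiv:2610.10509.
\bibitem[IM]{IM} V.~A.~Iskovskikh, Yu.~I.~Manin, {\em Three-dimensional quartics
and counterexamples to the L\"uroth problem}, Mat. Sb. 86 (1971).
\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu,
{\em Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.
\bibitem[KPZ]{KPZ} T.~Kishimoto, Yu.~Prokhorov, M.~Zaidenberg, {\em Group actions
on affine cones}, in: Affine algebraic geometry, CRM Proc. Lecture Notes 54,
Amer. Math. Soc., 2011.
\bibitem[Ko1]{Ko1} J.~Koll\'ar, {\em Nonrational hypersurfaces}, J. Amer. Math.
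Soc. 8 (1995).
\bibitem[Ko2]{Ko2} J.~Koll\'ar, {\em Rational curves on algebraic varieties},
Springer, 1996.
\bibitem[Ok]{Ok} A.~Okounkov, {\em Lectures on $K$-theoretic computations in
enumerative geometry}, arXiv:1512.07363.
\bibitem[Pu]{Pu} A.~V.~Pukhlikov, {\em Birational geometry of Fano hypersurfaces
of index two}, Math. Ann. 366 (2016).
\bibitem[Re]{Re} J.~V.~Rennemo, {\em Factorisability in $K$-theory},
arXiv:2512.09420.
\bibitem[Sch]{Sch} S.~Schreieder, {\em Stably irrational hypersurfaces of small
slopes}, J. Amer. Math. Soc. 32 (2019).
\bibitem[Se]{Se} G.~Segal, {\em Equivariant $K$-theory}, Publ. Math. IH\'ES 34
(1968).
\bibitem[TZ]{TZ} Yu.~Tschinkel, Z.~Zhang, {\em Universal torsors over quartic
del Pezzo surfaces and stable rationality}, arXiv:2608.20029.
\end{thebibliography}

\end{document}
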